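\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}

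\title{Lower bounds for the Euclidean minima of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Euclidean minimum of a CM field of discriminant $\pm D$ is at least $cD^{\delta}$, where $c,\delta>0$ are absolute constants. When the root discriminant tends to infinity, the exponent can be taken to be $1/6-o(1)$. In particular, the Euclidean minimum of a cyclotomic field lies between $D^{1/6-o(1)}$ and $D^{1/2}$.
\end{abstract}
\maketitle

\section{Introduction}

Given a number field $K$, write $\OO_K$ for its ring of integers, $D_K$ for the absolute value of its discriminant, and $\N$ for the absolute value of the norm to $\Q$. The \emph{Euclidean minimum}
\[
M(K)=\sup_{x\in K}\ \inf_{y\in\OO_K}\N(x-y)
\]
measures how large the remainder of a division in $\OO_K$ can be forced to be. The field is Euclidean for the norm if $M(K)<1$, and it is not if $M(K)>1$. We refer to Lemmermeyer \cite{Le1} for the history of the subject.

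Most of what is known about the size of $M(K)$ consists of upper bounds. Bayer-Fluckiger \cite{BF} proved that $M(K)\le 2^{-[K:\Q]}D_K$ for all $K$. The stronger inequality
\begin{equation}\label{E:upper}
M(K)\le 2^{-[K:\Q]}\sqrt{D_K},
\end{equation}
which in the totally real case goes by the name of Minkowski's conjecture, was obtained in \cite{BF} for cyclotomic fields, and by Bayer-Fluckiger and Maciak \cite{BFM} for all abelian fields of conductor $p^r$ with $p$ an odd prime and $r\ge2$. Their proofs bound $M(K)$ by the covering radius of a single lattice, and so make no use of the units of $K$. When there are many units, such a bound might be far from the truth. This raises the question whether $M(K)$ really grows like a power of $D_K$.

The answer is positive when the unit rank is at most one. This is elementary in rank zero, and in rank one Davenport \cite{Da1,Da2,Da3} and Cassels \cite{Ca} proved that $M(K)\ge c\sqrt{D_K}$; see \cite{vdL,Le2} for the case of quartic CM fields. Their method does not extend to higher rank, where the action of the units is rigid \cite{Ce,SW}. For CM fields of any fixed degree, the growth of the class number \cite{St} shows that only finitely many are Euclidean, and He \cite{He} has recently proved the corresponding statement for totally definite binary lattices. These results say that $M(K)\ge 1$, and give no rate of growth.

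Here we answer the question for all CM fields, with constants that do not depend on the degree.

\begin{thm}
There are absolute constants $c,\delta>0$ such that every CM field $K$ satisfies
\[
M(K)\ge c\,D_K^{\delta}.
\]
Moreover, $M(K)\ge D_K^{1/6-o(1)}$ as the root discriminant of $K$ tends to infinity.
\end{thm}

\noindent
Thus $\log M(K)$ and $\log D_K$ have the same order of magnitude as $K$ runs over all CM fields. The second assertion applies to the imaginary abelian fields. For those among them that satisfy \eqref{E:upper}, it shows that this bound can be improved at most in the value of the exponent. For example,
\[
p^{(1/6-o(1))p}\le M(\Q(\zeta_p))\le p^{p/2}
\]
as the prime $p$ tends to infinity. We do not determine the best exponent, and our results do not concern totally real fields.

\medskip
Here is an outline of the argument. If $M(K)$ is small, then every residue class modulo a small ideal contains an element $\alpha$ of small norm. This remark is classical; Lenstra \cite{Len3} used it for $\Q(\zeta_{32})$. In a CM field all conjugates of $\alpha/\bar\alpha$ lie on the unit circle, so we obtain many numbers of small height. We show in two ways that there cannot be so many.

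The first way is efficient when the root discriminant is large. The usual inequality between height and discriminant \cite{Ma} uses the Vandermonde determinant of one number, and gives nothing for cyclotomic fields. We use instead exponentially many elements $\alpha$, and evaluate at them monomials in nearly all the embeddings of $K$ at once. The resulting determinant is divisible by a large power of the discriminant. Comparing the size and the divisibility of such a determinant is in the spirit of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}.

The second way is efficient when the degree is large. The numbers $\alpha/\bar\alpha$ define well separated points on a torus, and we count these with the Kabatiansky--Levenshtein bound \cite{KL}, as Helfgott and Venkatesh \cite{HV} did for integral points on elliptic curves. The difficult case is that of a field having no prime ideal of small norm. There we have to control the pairs of points whose determinant is a unit, which are akin to the exceptional sequences of \cite{Len1}.

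\medskip
Notation is fixed in \S2, and the results are stated in \S3, for arbitrary ideal classes. In \S4 we pass from Euclidean minima to points on a torus. The determinant is studied in \S5 and the packing problem in \S6; these two sections are independent of each other. The proofs are completed in \S7, and \S8 deals with abelian fields and with fields that contain a CM field.

\section{Notation and definitions}

From now on $K$ is a CM field, that is, a totally imaginary quadratic extension of a totally real field $F$. We use the following symbols:
\begin{align*}
n&\ -\ \text{the degree of $F$, so that $[K:\Q]=2n$},\\
\Delta&\ -\ \text{the integer $D_K/D_F^2$, which is the norm of the discriminant of $K/F$},\\
\rho&\ -\ \text{the root discriminant $D_K^{1/2n}$},\\
\alpha\mapsto\bar\alpha&\ -\ \text{the non-trivial automorphism of $K/F$},\\
\sigma_1,\dots,\sigma_n&\ -\ \text{embeddings $K\to\C$ extending the $n$ embeddings $F\to\R$}.
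\end{align*}
Every embedding $\sigma:K\to\C$ satisfies $\sigma(\bar\alpha)=\overline{\sigma(\alpha)}$, and hence $\N(\alpha)=\prod_i|\sigma_i(\alpha)|^2$. Ideals are non-zero. The absolute norm of an ideal of $K$ is denoted by $\N$, and that of an ideal of another field $E$ by $\N_E$. For a prime number $p$, the index $(p)$ stands for localization at $p$. The unit circle in $\C$ is denoted by $\T$.

\begin{definition}
The \emph{Euclidean minimum} of a fractional ideal $\fa$ of $K$ is
\[
M(\fa)=\sup_{x\in K}\ \inf_{y\in\fa}\ \frac{\N(x-y)}{\N(\fa)}.
\]
\end{definition}

This number depends only on the class of $\fa$, and $M(\OO_K)=M(K)$. A class that is Euclidean for the norm in the sense of Lenstra \cite{Len2} has $M(\fa)\le1$.

\begin{definition}
A \emph{code} in $\T^n$ is a finite subset in which any two distinct points differ in every coordinate. For distinct points $u,v$ of a code, set
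\[
G(u,v)=\sum_{i=1}^n\ell(u_i,v_i),\qquad\text{where }\ \ell(z,w)=-\log|z-w|.
\]
\end{definition}

Note that $\ell\ge-\log2$, and that $G(u,v)$ is large when $u$ and $v$ are close.

\section{Lower bounds -- statement of the results}

In the following statements $K$ is any CM field and $\fa$ is any fractional ideal of $K$. They are proved in \S7.

\begin{theorem}\label{T:main}
There are absolute constants $c,\delta>0$ such that
\[
M(\fa)\ge c\,D_K^{\delta}.
\]
\end{theorem}

This is a combination of the next two theorems. The first one is the stronger when $\rho$ is large, and the second one when $\rho$ is bounded.

\begin{theorem}\label{T:disc}
There is an absolute constant $C>0$ such that
\begin{equation}\label{E:disc}
M(\fa)\ge\frac{D_K^{1/6}\,\Delta^{1/3}}{\bigl(C(1+\log\rho)\bigr)^{4n}}.
\end{equation}
In particular, $M(\fa)\ge D_K^{1/6-o(1)}$ as $\rho\to\infty$. Moreover, for every prime number $q$ that does not ramify in $F$,
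\begin{equation}\label{E:explicit}
M(\fa)\ge(2q^2)^{-n}\,\Delta^{1/2}\,D_F^{\frac13-\frac1{6q}}.
\end{equation}
\end{theorem}

\begin{theorem}\label{T:degree}
There are absolute constants $\eta>0$ and $n_0$ such that $M(\fa)\ge e^{\eta n}$ whenever $n\ge n_0$.
\end{theorem}

Only finitely many number fields have a given discriminant. Together with the bound $M(K)\le D_K$ of \cite{BF}, Theorem \ref{T:main} therefore gives

\begin{corollary}
All but finitely many CM fields satisfy $D_K^{\delta/2}\le M(K)\le D_K$. For every $B$, only finitely many CM fields have an ideal $\fa$ with $M(\fa)\le B$. In particular, only finitely many CM fields have an ideal class that is Euclidean for the norm.
\end{corollary}

\section{Residue classes and points on a torus}

The Euclidean minimum enters the proofs only through the following observation.

\begin{lemma}\label{L:rep}
Let $\fq$ be an ideal of $\OO_F$, and set $\fb=\fq^{-1}\fa$. Every class of $\fb/\fq\fb$ contains an element $\alpha$ with
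\[
\N(\alpha)\le\N_F(\fq)^2\,M(\fa)\,\N(\fb).
\]
\end{lemma}

\begin{proof}
The class has the form $x+\fa$. On this set $\N(\alpha)/\N(\fb)$ is an integer, so $\N$ attains its infimum. The infimum is at most $M(\fa)\N(\fa)$, and $\N(\fa)=\N_F(\fq)^2\N(\fb)$.
\end{proof}

For $\alpha,\alpha'\in K$ set
\[
[\alpha,\alpha']=\alpha\bar\alpha'-\bar\alpha\alpha'.
\]
This form is $F$-bilinear and alternating, and $[\omega,\omega']^2$ is the discriminant of an $F$-basis $\omega,\omega'$ of $K$. A fractional ideal $\fb$ of $K$ is a projective $\OO_F$-module of rank two. Let $\fm=\fm(\fb)\subset K$ be the $\OO_F$-module generated by the $[\alpha,\alpha']$ with $\alpha,\alpha'\in\fb$. It is isomorphic to $\bigwedge^2\fb$, and $\fm^2$ is the discriminant of $\fb$ over $\OO_F$. Consequently
\begin{equation}\label{E:m}
\N(\fm\OO_K)=\N_F(\fm^2)=\Delta\,\N(\fb)^2.
\end{equation}

\begin{proposition}\label{P:code}
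Let $\fq\ne\OO_F$ be an ideal of $\OO_F$ of norm $Q$. There exist a code $U\subset\T^n$ with $Q$ points and a function $a:U\to\R$ such that
\begin{enumerate}
\item $a(u)\le\log Q+\frac12\log M(\fa)$ for all $u\in U$;
\item for distinct $u,v\in U$ there is an ideal $\fc\subset\OO_F$ with
\[
G(u,v)=a(u)+a(v)-\log\N_F(\fc).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\fb=\fq^{-1}\fa$, and let $\omega,\omega'\in\fb$ represent a basis of $\fb/\fq\fb$ over $\OO_F/\fq$. Then $[\omega,\omega']$ represents a basis of $\fm/\fq\fm$. For each $\xi\in\OO_F/\fq$, let $\alpha_\xi\equiv\xi\omega+\omega'$ be given by Lemma \ref{L:rep}. If $\xi\ne\xi'$, then
\[
[\alpha_\xi,\alpha_{\xi'}]\equiv(\xi-\xi')[\omega,\omega']\not\equiv0\pmod{\fq\fm}.
\]
Hence $[\alpha_\xi,\alpha_{\xi'}]\OO_F=\fc\fm$ for a non-zero ideal $\fc\subset\OO_F$. To $\alpha=\alpha_\xi$ we attach
\[
u=\bigl(\sigma_i(\alpha/\bar\alpha)\bigr)_{i}\in\T^n,\qquad a(u)=\frac12\log\frac{\N(\alpha)}{\Delta^{1/2}\N(\fb)}.
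\]
Then (1) follows from Lemma \ref{L:rep}. If $v$ is attached to $\alpha'=\alpha_{\xi'}$, then \eqref{E:m} gives
\[
\prod_{i=1}^n|u_i-v_i|=\prod_{i=1}^n\frac{|\sigma_i[\alpha,\alpha']|}{|\sigma_i\alpha|\,|\sigma_i\alpha'|}
=\frac{\N_F(\fc)\,\Delta^{1/2}\,\N(\fb)}{\N(\alpha)^{1/2}\,\N(\alpha')^{1/2}}.
\]
So $u$ and $v$ differ in every coordinate, and (2) holds.
\end{proof}

\section{Determinants and the discriminant}

Let $E\subset\C$ be the Galois closure of $K$. Let $I\subset\{1,\dots,n\}$ have $s\ge1$ elements, let $k\ge1$ be an integer, and set
\[
m=(k+1)^s,\qquad\nu=\frac{k(2k+1)}{6(k+1)}\,m.
\]
For $\bj\in\{0,\dots,k\}^I$ and $\alpha,\alpha_1,\dots,\alpha_m\in K$, define
\[
\Phi_{\bj}(\alpha)=\prod_{i\in I}\sigma_i(\alpha)^{j_i}\sigma_i(\bar\alpha)^{k-j_i},\qquad
V(\alpha_1,\dots,\alpha_m)=\det\bigl(\Phi_{\bj}(\alpha_t)\bigr)_{t,\bj}\in E.
\]
We shall see that $V$ vanishes if all the $\alpha_t$ have small norm, and that it does not vanish if they lie in suitable residue classes.

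Let $\omega,\omega'$ be an $F$-basis of $K$, and write $\alpha_t=x_t\omega+y_t\omega'$. The $k$-th symmetric power of a $2\times2$ matrix $g$ has determinant $(\det g)^{k(k+1)/2}$. Applying this for each $i\in I$, we get
\begin{equation}\label{E:basis}
V=\pm\prod_{i\in I}\sigma_i[\omega,\omega']^{km/2}\cdot\det\Bigl(\prod_{i\in I}\sigma_i(x_t)^{j_i}\sigma_i(y_t)^{k-j_i}\Bigr)_{t,\bj}.
\end{equation}
The next two lemmas describe the divisibility of the last factor.

\begin{lemma}\label{L:poly}
Let $R$ be an integral domain of characteristic zero, and let $P_t,Q_t\in R[X]$ for $1\le t\le m$. Then
\[
\det\Bigl(\prod_{i\in I}P_t(X_i)^{j_i}Q_t(X_i)^{k-j_i}\Bigr)_{t,\bj}
\]
is divisible in $R[X_i:i\in I]$ by the product of the $(X_i-X_{i'})^{\nu}$ over the pairs $i<i'$ in $I$.
\end{lemma}

\begin{proof}
Fix $i<i'$. Consider the $\Q$-vector space of forms of bidegree $(k,k)$ in $(x,y)$ and $(x',y')$. For $0\le l\le k$, the forms divisible by $(xy'-x'y)^l$ make up a subspace of dimension $(k+1-l)^2$. In a basis adapted to this filtration, the exponents of $xy'-x'y$ add up to
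\[
\sum_{l=1}^k(k+1-l)^2=\frac{k(k+1)(2k+1)}6.
\]
The columns of our matrix fall into $(k+1)^{s-2}$ blocks, in each of which only $j_i$ and $j_{i'}$ vary. Replace the monomials by the adapted basis in every block. This multiplies the determinant by a non-zero rational number. Since $X_i-X_{i'}$ divides $P_t(X_i)Q_t(X_{i'})-P_t(X_{i'})Q_t(X_i)$ for all $t$, the determinant is divisible by $(X_i-X_{i'})^{\nu}$ over the fraction field of $R$. The linear forms $X_i-X_{i'}$ are pairwise coprime, so it is divisible by the product. The quotient has coefficients in $R$, because each linear form is monic in one variable.
\end{proof}

For $i\ne i'$, let $\fd_{ii'}$ be the ideal of $\OO_E$ generated by the $\sigma_i(x)-\sigma_{i'}(x)$ with $x\in\OO_F$. The following is a standard fact about the different.

\begin{lemma}\label{L:local}
Let $\fP$ be a prime of $E$ above $p$. There exist a discrete valuation ring $R\supset\OO_E$, with a valuation $v$ extending that of $\fP$, and elements $\theta_1,\dots,\theta_n\in R$ such that
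\begin{enumerate}
\item for every $x\in\OO_{F,(p)}$ there is $P\in R[X]$ with $\sigma_i(x)=P(\theta_i)$ for all $i$;
\item $v(\theta_i-\theta_{i'})=v(\fd_{ii'})$ for all $i\neq i'$;
\item the sum of the $v(\fd_{ii'})$ over all ordered pairs $i\ne i'$ equals $v(D_F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the ring of integers of a finite unramified extension of $\Q_p$ whose residue field has at least $n$ elements and contains the residue fields of all primes of $F$ above $p$. Then $\OO_F\otimes W$ is a product of at most $n$ complete discrete valuation rings, each totally ramified over $W$. Choose uniformizers $\pi_l$ of the factors, and elements $c_l\in W$ that are distinct modulo $p$. The minimal polynomials of the $c_l+\pi_l$ are pairwise coprime modulo $p$. Hence $\OO_F\otimes W=W[\theta]$ with $\theta=(c_l+\pi_l)_l$.

Let $R$ be the ring of integers of a finite extension of $E_{\fP}$ containing $W$. Extend each $\sigma_i$ to a $W$-algebra map $\OO_F\otimes W\to R$, and set $\theta_i=\sigma_i(\theta)$. Then (1) is clear, and it implies that $\theta_i-\theta_{i'}$ divides $\fd_{ii'}$. Conversely $\theta_i-\theta_{i'}\in\fd_{ii'}R$, as $\theta$ is a $W$-linear combination of elements of $\OO_F$. This gives (2). Finally, $D_F$ is the discriminant of $W[\theta]$ up to a unit, which gives (3).
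\end{proof}

Set $w_{ii'}=\log\N_E(\fd_{ii'})/[E:\Q]\ge0$. By (3), the sum of these numbers over all ordered pairs is $\log D_F$. The Galois group of $E$ permutes the embeddings of $F$ transitively and preserves the $w_{ii'}$. Therefore $\sum_{i'\ne i}w_{ii'}=\frac1n\log D_F$ for every $i$. Summing over $i\in I$, and subtracting the terms with $i'\notin I$, which contribute at most $\frac{n-s}n\log D_F$, we obtain
\begin{equation}\label{E:w}
\sum_{\substack{i,i'\in I\\ i<i'}}w_{ii'}\ge\frac{2s-n}{2n}\log D_F.
\end{equation}

\begin{proposition}\label{P:det}
Let $\fb$ be a fractional ideal of $K$, and let $\alpha_1,\dots,\alpha_m\in\fb$ satisfy $\N(\alpha_t)\le B\,\N(\fb)$ for all $t$. If $V(\alpha_1,\dots,\alpha_m)\ne0$, then
\[
B\ge2^{-n}\Delta^{1/2}D_F^{\gamma},\qquad\text{where }\ \gamma=\Bigl(\frac13-\frac1{6(k+1)}\Bigr)\Bigl(2-\frac ns\Bigr).
\]
\end{proposition}

\begin{proof}
Let $\fP$ be a prime of $E$ above $p$. The ring $\OO_{F,(p)}$ is principal, so $\fb_{(p)}$ has a basis $\omega,\omega'$ over it, and $[\omega,\omega']$ generates $\fm_{(p)}$. Use this basis in \eqref{E:basis}. By Lemma \ref{L:local}, the last factor of \eqref{E:basis} is the value at $(\theta_i)_{i\in I}$ of a determinant as in Lemma \ref{L:poly}. Its valuation is thus at least $\nu\sum v(\fd_{ii'})$, summed over the pairs $i<i'$ in $I$. As $\fP$ is arbitrary,
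\[
V\in\prod_{i\in I}\bigl(\sigma_i(\fm)\OO_E\bigr)^{km/2}\prod_{\substack{i,i'\in I\\ i<i'}}\fd_{ii'}^{\,\nu}.
\]
Let $A$ be the average of $\log|\tau V|$ over $\tau\in\mathrm{Gal}(E/\Q)$. Since $V\ne0$, taking norms and using \eqref{E:m} and \eqref{E:w} yields
\[
A\ge\frac{kms}{4n}\log\bigl(\Delta\N(\fb)^2\bigr)+\nu\,\frac{2s-n}{2n}\log D_F.
\]
On the other hand, since $K$ is a CM field, all the entries $\tau\Phi_{\bj}(\alpha_t)$ of row $t$ have the same absolute value $\prod_{i\in I}|\tau\sigma_i\alpha_t|^k$. By Hadamard's inequality,
\[
|\tau V|\le m^{m/2}\prod_{t=1}^m\prod_{i\in I}|\tau\sigma_i\alpha_t|^k.
\]
The average of $\log|\tau\sigma_i\alpha_t|$ over $\tau$ is $\frac1{2n}\log\N(\alpha_t)$, and so
\[
A\le\frac{ms}2\log(k+1)+\frac{kms}{2n}\log\bigl(B\,\N(\fb)\bigr).
\]
Compare the two estimates and divide by $kms/2n$. The terms in $\N(\fb)$ cancel, and we are left with
\[
\log B\ge\frac12\log\Delta+\gamma\log D_F-\frac nk\log(k+1).
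\]
It remains to note that $k+1\le2^k$.
\end{proof}

We now turn to non-vanishing. We use the convention $0^0=1$.

\begin{lemma}\label{L:finite}
Let $S$ be a product of finite fields of characteristic $q$, with $q^s$ elements, and let $\phi_1,\dots,\phi_s$ be the ring homomorphisms $S\to\overline{\mathbb F}_q$. The functions $\prod_i\phi_i^{j_i}$ with $0\le j_i<q$ are linearly independent on $S$.
\end{lemma}

\begin{proof}
If $S$ is a field, the homomorphisms are $\phi,\phi^q,\dots,\phi^{q^{s-1}}$. The functions are then the $\phi^j$ with $0\le j<q^s$, and their values form an invertible Vandermonde matrix. In general we get a tensor product of such matrices.
\end{proof}

\begin{proposition}\label{P:nonzero}
Let $q$ be a prime number, and let $s$ be the sum of the residue degrees of those primes of $F$ above $q$ that are unramified over $\Q$. Suppose that $s\ge1$, and let $k=q-1$. For every fractional ideal $\fb$ of $K$, there exist a set $I$ with $s$ elements and $m=q^s$ classes of $\fb/q\fb$ such that $V(\alpha_1,\dots,\alpha_m)\ne0$ for all representatives $\alpha_1,\dots,\alpha_m$ of these classes.
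\end{proposition}

\begin{proof}
Let $S$ be the product of the residue fields of the primes in question, and let $\xi_1,\dots,\xi_m\in\OO_F$ represent its elements. Fix a prime $\fQ$ of $E$ above $q$. Let $I$ be the set of $i$ for which the prime $\OO_F\cap\sigma_i^{-1}(\fQ)$ is unramified. The embeddings of an unramified extension of $\Q_q$ correspond bijectively to those of its residue field. Hence $|I|=s$, and the reductions modulo $\fQ$ of the $\sigma_i$ with $i\in I$ are exactly the homomorphisms $S\to\overline{\mathbb F}_q$.

Let $\omega,\omega'\in\fb$ be a basis of $\fb_{(q)}$ over $\OO_{F,(q)}$, and take the classes of the $\xi_t\omega+\omega'$. In \eqref{E:basis} we then have $x_t\equiv\xi_t$ and $y_t\equiv1$ modulo $q$. By Lemma \ref{L:finite}, the last factor of \eqref{E:basis} is non-zero modulo $\fQ$.
\end{proof}

\section{Geometry of codes on the torus}

This section involves no number fields. Its purpose is to show that the codes of Proposition \ref{P:code} cannot exist when $n$ is large and $M(\fa)^{1/n}$ is close to $1$.

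We need two elementary facts about $\ell$. First, Hadamard's inequality for the Vandermonde determinant shows that, for $k\ge2$ distinct points $z_1,\dots,z_k\in\T$,
\begin{equation}\label{E:mean}
\binom k2^{-1}\sum_{t<t'}\ell(z_t,z_{t'})\ge-\frac{\log k}{k-1}.
\end{equation}
Second, for $0<\lambda\le\frac12$ and $z,w\in\T$, set
\[
\ell_\lambda(z,w)=-\log|z-(1-\lambda)w|=\sum_{j\ge1}\frac{(1-\lambda)^j}j\,\mathrm{Re}\,(z^j\bar w^j).
\]
The series shows that $\ell_\lambda$ is a positive semidefinite kernel, and $\ell_\lambda(z,z)=\log(1/\lambda)$. From $|z-(1-\lambda)w|^2=\lambda^2+(1-\lambda)|z-w|^2$ we get, for every real $T$,
\begin{equation}\label{E:smooth}
\min(\ell,T)-\lambda^2e^{2T}\le\ell_\lambda\le\ell+\lambda.
\end{equation}

We also use the theorem of Kabatiansky and Levenshtein \cite{KL}. Fix $0<\kappa<1$ and let $r=(1-\sqrt{1-\kappa^2})/(2\sqrt{1-\kappa^2})$. The theorem says that a family of unit vectors of $\R^N$ with pairwise inner products at most $\kappa$ has at most
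\[
\exp\bigl(N((1+r)\log(1+r)-r\log r+o(1))\bigr)
\]
members as $N\to\infty$. When $\kappa\to0$ we have $r\sim\kappa^2/4$. So if $\kappa$ is small enough, and $N$ is large in terms of $\kappa$, the family has at most
\begin{equation}\label{E:KL}
\exp\bigl(N\kappa^2\log(1/\kappa)\bigr)
\end{equation}
members.

\begin{lemma}\label{L:KL}
There is an absolute constant $\beta_0\in(0,1)$ with the following property. If $0<\beta\le\beta_0$ and $n$ is large in terms of $\beta$, then a code in $\T^n$ with $G(u,v)\le\beta n$ for all $u\ne v$ has at most $e^{\beta n/20}$ points.
\end{lemma}

\begin{proof}
We first bound $\ell$ from below by a trigonometric polynomial; the best bounds of this kind are in \cite{CV}, but a simple one will do. Let $L=\lceil1/\beta\rceil$. Set $c_j=(2L-j)/L^2$ for $0\le j\le L$, and $c_j=1/j$ for $j\ge L$. This sequence is convex and tends to $0$. Hence $c_0/2+\sum_{j\ge1}c_j\cos j\theta\ge0$ for $0<\theta<2\pi$, since two summations by parts turn the series into a non-negative combination of Fej\'er kernels. As $\ell(e^{i\theta},1)=\sum_{j\ge1}j^{-1}\cos j\theta$, it follows that
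\[
\sum_{j=1}^{L-1}b_j\cos j\theta\le\ell(e^{i\theta},1)+\frac1L,\qquad\text{where }\ b_j=\frac1j-c_j=\frac1j\Bigl(1-\frac jL\Bigr)^2.
\]
Send a point $u$ of the code to the vector $(b_j^{1/2}u_i^j)_{i,j}$ of $\C^{n(L-1)}=\R^N$, where $N\le2n/\beta$. All these vectors have squared length $n\sum b_j\ge n(\log L-2)$, and their pairwise inner products are at most $2\beta n$. We apply \eqref{E:KL} with $\kappa=2\beta/(\log L-2)$. The logarithm of the number of points is then at most
\[
\beta n\cdot\frac{8\log(1/\kappa)}{(\log L-2)^2}.
\]
The fraction tends to $0$ with $\beta$, because $\log(1/\kappa)\sim\log L$.
\end{proof}

Next we show that a code on which $G$ is nearly constant is very small.

\begin{lemma}\label{L:clique}
There is an absolute constant $C_0$ such that the following holds for large $n$. Let $b\le2n$, and let $A\subset\T^n$ be a code with $b-2\le G(u,v)\le b$ for all $u\ne v$. Then $|A|<C_0n^2$.
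\end{lemma}

\begin{proof}
Let $C_0$ be a large integer, and suppose that $|A|\ge C_0n^2$. As $\ell\ge-\log2$, we have $b\ge-n$, and $\ell(u_i,v_i)\le3n$ for all $i$ and all $u\ne v$. Take $\lambda=e^{-4n}$, and set
\[
H(u,v)=\sum_{i=1}^n\ell_\lambda(u_i,v_i)-b.
\]
Then $H(u,u)\le5n^2$, and \eqref{E:smooth} with $T=3n$ gives $|H(u,v)|\le3$ for $u\ne v$. For a real function $\mu$ on $A$, let
\[
E_i(\mu)=\sum_{u,v\in A}\mu(u)\mu(v)\,\ell_\lambda(u_i,v_i).
\]
Each $E_i$ is a positive semidefinite quadratic form.

Let $\mu$ be the uniform probability measure on $A$. Then $\sum_iE_i(\mu)\le b+3+5\le10n$. Fix $i$ with $E_i(\mu)\le10$. There is a subset $A'\subset A$ with at least $n^2$ points whose $i$-th coordinates lie in an arc of length $2\pi/C_0$. The uniform probability measure $\mu'$ on $A'$ satisfies, for large $n$,
\[
E_i(\mu')\ge-\log(\lambda+2\pi/C_0)\ge\log(C_0/7).
\]
The function $\psi=\mu'-\mu$ has $\sum\psi=0$, $\sum|\psi|\le2$ and $\sum\psi^2\le1/|A'|\le n^{-2}$. Therefore
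\[
E_i(\psi)\le\sum_{i'=1}^nE_{i'}(\psi)=\sum_{u,v\in A}\psi(u)\psi(v)H(u,v)\le12+5.
\]
The triangle inequality for $\sqrt{E_i}$ now gives $\sqrt{\log(C_0/7)}\le\sqrt{10}+\sqrt{17}$. This is false if $C_0$ is large enough.
\end{proof}

The following proposition will be applied to fields that have no small prime ideals.

\begin{proposition}\label{P:gap}
For every $\eps>0$ there is $\beta>0$ such that, for all large $n$ and all $h\in[\eps,\log2]$, there do not exist a code $U\subset\T^n$ and a function $a:U\to\R$ with the following three properties:
\begin{enumerate}
\item $|U|\ge e^{hn}$;
\item $a(u)\le(h+\beta/2)n$ for all $u\in U$;
\item for distinct $u,v\in U$, the number $a(u)+a(v)-G(u,v)$ is either $0$ or at least $hn$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $\beta$ small in terms of $\eps$, and then $n$ large in terms of $\eps$ and $\beta$. Set
\[
T=\beta^{-1/2},\qquad\lambda=e^{-2T},\qquad k=\lceil\beta^{-2}\rceil.
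\]
We may assume that $\lambda\le\beta$ and $(\log k)/(k-1)\le\beta/2$. Suppose that $U$ and $a$ exist. Call two distinct points \emph{adjacent} if the number in (3) is $0$. We shall find a subset of $U$ without adjacent pairs that contradicts Lemma \ref{L:KL}.

\medskip\noindent
\emph{Step 1: passing to a subset.} By (2) and (3), the values of $a$ lie in $[-2n,n]$. Let $d=(h-\beta)n$, and cut $\T$ into at most $7e^d$ arcs of length at most $e^{-d}$. By the pigeonhole principle there is a subset $A\subset U$ with
\[
|A|\ge\frac{e^{\beta n}}{21n}\ge e^{\beta n/2},
\]
on which $a$ varies by at most $1$ and the first coordinate stays in one arc. For distinct $u,v\in A$, set
\[
g_1(u,v)=\ell(u_1,v_1)-d\ge0,\qquad g_i(u,v)=\ell(u_i,v_i)\quad(2\le i\le n),
\]
and $G'=\sum_ig_i=G-d$. Let $b=2\max_Aa$, so that $b\le(2h+\beta)n\le2n$. For distinct $u,v\in A$ we have
\begin{align}
&b-2\le G(u,v)\le b&&\text{if $u,v$ are adjacent},\label{E:adj}\\
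&G'(u,v)\le b-d-hn\le2\beta n&&\text{if they are not}.\label{E:nonadj}
\end{align}

\medskip\noindent
\emph{Step 2: adjacent points are close.} By \eqref{E:adj} and Lemma \ref{L:clique}, the set $A$ does not contain $C_0n^2$ pairwise adjacent points. The Ramsey number $R(k,r)$ is at most $\binom{k+r-2}{k-1}\le r^{k-1}$. Hence
\begin{equation}\label{E:ramsey}
\text{among any $n^{3k}$ points of $A$ there are $k$ pairwise non-adjacent ones.}
\end{equation}
Take $k$ such points. By \eqref{E:mean} and $g_1\ge0$, the mean of $G'$ over their pairs is at least $-\beta n/2$. So \eqref{E:nonadj} gives $b-d\ge(h-\beta/2)n$, and then \eqref{E:adj} gives
\begin{equation}\label{E:close}
G'(u,v)\ge(\eps-\beta)n\qquad\text{if $u,v\in A$ are adjacent}.
\end{equation}

\medskip\noindent
\emph{Step 3: a point has few neighbours.} Fix $u\in A$. For a point $v\in A$ adjacent to $u$, set $m_i(v)=\max(0,\lfloor g_i(u,v)/T\rfloor)$. Let $r=\lceil4\beta n/T\rceil$. We count separately the neighbours with $\sum_im_i(v)\ge r$ and those with $\sum_im_i(v)<r$.

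To a neighbour $v$ of the first kind, attach integers $l_i$ with $0\le l_i\le m_i(v)$ and $\sum l_i=r$. Since $r=\lceil4\beta^{3/2}n\rceil$, the number of possible vectors $(l_i)$ is at most
\[
\binom{n+r}r\le\Bigl(\frac{2en}r\Bigr)^r\le e^{\beta n/10}.
\]
Suppose that $v\ne v'$ have the same vector. If $l_i\ge1$, then the triangle inequality in $\C$ gives
\[
g_i(v,v')\ge l_iT-\log2\ge\tfrac34l_iT.
\]
These coordinates thus contribute at least $3\beta n$ to $G'(v,v')$. For the other coordinates we use \eqref{E:mean} and $g_1\ge0$. It follows that for any $k$ neighbours with the same vector, the mean of $G'$ over their pairs is at least $\frac52\beta n$. By \eqref{E:nonadj}, two of them are adjacent. So by \eqref{E:ramsey}, there are fewer than $n^{3k}e^{\beta n/10}$ neighbours of the first kind.

Now let $v$ be of the second kind, so that $T\sum_im_i(v)\le4\beta n$. We have $g_i(u,v)\le\min(g_i(u,v),T)+Tm_i(v)$, and hence \eqref{E:close} gives
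\[
\sum_{i=1}^n\min(g_i(u,v),T)\ge(\eps-5\beta)n.
\]
Consider the positive semidefinite kernel $\Gamma(x,y)=\sum_{i\ge2}\ell_\lambda(x_i,y_i)$ on $A$. Its diagonal values are at most $2Tn$. Since $\lambda^2e^{2T}=\lambda\le\beta$, the lower bound in \eqref{E:smooth} gives
\[
\Gamma(u,v)\ge(\eps-6\beta)n-T\ge\eps n/2.
\]
If $v\ne v'$ are not adjacent, then the upper bound in \eqref{E:smooth}, together with \eqref{E:nonadj} and $g_1\ge0$, gives $\Gamma(v,v')\le3\beta n$. Suppose that $v^{(1)},\dots,v^{(k)}$ are pairwise non-adjacent neighbours of the second kind. By the Cauchy--Schwarz inequality,
\[
\Bigl(\frac{k\eps n}2\Bigr)^2\le\Gamma(u,u)\sum_{t,t'}\Gamma(v^{(t)},v^{(t')})\le2Tn\,(2Tnk+3\beta nk^2).
\]
This implies $\eps^2/4\le4\beta+6\beta^{1/2}$, which is false for small $\beta$. By \eqref{E:ramsey}, there are fewer than $n^{3k}$ neighbours of the second kind.

\medskip\noindent
\emph{Step 4: conclusion.} By Step 3, every point of $A$ has at most $e^{\beta n/4}-1$ neighbours in $A$. Choosing points greedily, we find $A'\subset A$ with no adjacent pairs and $|A'|\ge e^{\beta n/4}$. Delete the first coordinate. By \eqref{E:nonadj} and $g_1\ge0$, we obtain a code in $\T^{n-1}$ with $|A'|$ points on which $G\le2\beta n\le3\beta(n-1)$. Lemma \ref{L:KL} gives $|A'|\le e^{3\beta n/20}$, a contradiction.
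\end{proof}

\section{Lower bounds -- proof of the results}

\begin{proof}[Proof of Theorem \ref{T:disc}]
Let $q$ and $s\ge1$ be as in Proposition \ref{P:nonzero}, and let $\fb=q^{-1}\fa$. By Lemma \ref{L:rep}, the classes given by that proposition have representatives with $\N(\alpha_t)\le q^{2n}M(\fa)\N(\fb)$. Proposition \ref{P:det}, with $k=q-1$, shows that
\begin{equation}\label{E:general}
M(\fa)\ge(2q^2)^{-n}\Delta^{1/2}D_F^{\gamma},\qquad\gamma=\Bigl(\frac13-\frac1{6q}\Bigr)\Bigl(2-\frac ns\Bigr).
\end{equation}
If $q$ does not ramify in $F$, then $s=n$, and this is \eqref{E:explicit}.

For \eqref{E:disc} we need a small prime that is only slightly ramified. A prime ideal with ramification index $e$ occurs in the different with exponent at least $e-1$, and $e-1\ge e/2$ if $e\ge2$. Therefore $n-s\le2v_q(D_F)$. Set $\Lambda=1+\log\rho$, so that
\[
\sum_qv_q(D_F)\log q=\log D_F\le n\Lambda.
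\]
By Chebyshev's estimates there is an absolute constant $C_1$ such that the sum of $\log q$ over the primes $q\in[\Lambda,C_1\Lambda^2]$ is at least $4\Lambda^2$. One of these primes thus has $v_q(D_F)\le n/(4\Lambda)$. For this prime, $n-s\le n/(2\Lambda)$ and $s\ge n/2$. Hence $2-n/s\ge1-1/\Lambda$, and
\[
\gamma\ge\Bigl(\frac13-\frac1{6\Lambda}\Bigr)\Bigl(1-\frac1\Lambda\Bigr)\ge\frac13-\frac1{2\Lambda}.
\]
So $D_F^\gamma\ge e^{-n/2}D_F^{1/3}$, and \eqref{E:general} gives
\[
M(\fa)\ge(2e^{1/2}C_1^2\Lambda^4)^{-n}\,\Delta^{1/2}D_F^{1/3}.
\]
This is \eqref{E:disc}, since $\Delta^{1/2}D_F^{1/3}=D_K^{1/6}\Delta^{1/3}$. Finally $D_K=\rho^{2n}$, so the denominator in \eqref{E:disc} is $D_K^{o(1)}$ as $\rho\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:degree}]
Let $\eps=\beta_0/5$, with $\beta_0$ as in Lemma \ref{L:KL}. Let $\beta$ be given by Proposition \ref{P:gap}, and set $\eta=\min(\eps,\beta)$. Suppose that $n$ is large and that $M(\fa)<e^{\eta n}$. Let $\fp$ be a prime ideal of $F$ of least norm, and write $\N_F(\fp)=e^{hn}$. Looking at the primes above $2$, we see that $h\le\log2$.

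If $h\le\eps$, then some power $\fq$ of $\fp$ has norm $Q$ with $e^{\eps n}\le Q\le e^{2\eps n}$. Proposition \ref{P:code} provides a code with $Q$ points on which
\[
G\le2\log Q+\log M(\fa)\le5\eps n.
\]
By Lemma \ref{L:KL} we get $Q\le e^{\eps n/4}$, a contradiction.

If $h>\eps$, we apply Proposition \ref{P:code} with $\fq=\fp$. By the choice of $\fp$, every ideal $\fc\subset\OO_F$ has $\log\N_F(\fc)=0$ or $\log\N_F(\fc)\ge hn$. So the resulting code has the three properties of Proposition \ref{P:gap}, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Theorem \ref{T:disc}, there is an absolute constant $\rho_0>1$ such that $M(\fa)\ge D_K^{1/7}$ if $\rho\ge\rho_0$. If $\rho<\rho_0$ and $n\ge n_0$, then Theorem \ref{T:degree} gives
\[
M(\fa)\ge e^{\eta n}\ge D_K^{\eta/(2\log\rho_0)}.
\]
Let $\delta$ be the smaller of the two exponents. In the remaining case, $D_K\le\rho_0^{2n_0}$. Taking $x\in\frac12\fa\setminus\fa$ in the definition of $M(\fa)$ shows that $M(\fa)\ge4^{-n}$. So the theorem holds with $c=(4\rho_0^{2\delta})^{-n_0}$.
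\end{proof}

\section{Abelian fields and fields with a CM subfield}

\subsection{Imaginary abelian fields}
Let $K$ be an imaginary abelian field of conductor $f$. If $p^r$ exactly divides $f$, with $r\ge1$, then the characters of $K$ whose conductor is not divisible by $p^r$ form a proper subgroup. The conductor--discriminant formula therefore gives $\rho\ge\sqrt f$, and $\rho$ tends to infinity in this family. We can now set Theorem \ref{T:disc} against the upper bounds of \cite[Proposition 10.1]{BF} and \cite[Corollary 3.3]{BFM}.

\begin{corollary}
As $K$ runs over the imaginary abelian fields, $M(K)\ge D_K^{1/6-o(1)}$. For cyclotomic fields we thus have
\[
D_K^{1/6-o(1)}\le M(K)\le D_K^{1/2}.
\]
If $K$ is an imaginary abelian field of degree $2n$ and conductor $p^r$, where $p$ is an odd prime and $r\ge2$, then
\[
8^{-n}D_K^{1/8}\le M(K)\le4^{-n}D_K^{1/2}.
\]
\end{corollary}

The last lower bound is \eqref{E:explicit} with $q=2$, and it holds for every odd conductor.

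We do not know whether $\log M(K)/\log D_K$ has a limit along the cyclotomic fields. If the class number of $F$ is $D_K^{o(1)}$, then the principal ideals of $K$, ordered by norm, have density $D_K^{-1/4+o(1)}$. This suggests the value $1/4$, but it is only a heuristic.

\subsection{Fields containing a CM field}
In fixed degree, the determinant of \S5 also gives information about fields that are not CM.

\begin{proposition}
For every $d$ and every $\eps>0$ there is $c(d,\eps)>0$ such that
\[
M(L)\ge c(d,\eps)\,D_K^{1/6-\eps}
\]
for every number field $L$ of degree $d$ and every CM subfield $K$ of $L$.
\end{proposition}

\begin{proof}
Let $r=[L:K]$, $k=\lceil1/\eps\rceil$ and $I=\{1,\dots,n\}$. By Chebyshev's estimates there is a prime $q>rk$ not dividing $D_K$ with $q\le C(d,\eps)\log D_K$. As in Lemma \ref{L:rep}, every $\xi\in\OO_K$ is congruent modulo $q\OO_L$ to an element of $\OO_L$ whose norm has absolute value at most $q^dM(L)$. Let $\alpha_\xi\in\OO_K$ be the norm of this element from $L$ to $K$. Then
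\[
\alpha_\xi\equiv\xi^r\pmod{q\OO_K},\qquad\N(\alpha_\xi)\le q^dM(L).
\]
Modulo a prime of $E$ above $q$, the functions $\xi\mapsto\Phi_{\bj}(\xi^r)$ are distinct monomials, with exponents less than $q$, in the $2n$ homomorphisms $\OO_K/q\OO_K\to\overline{\mathbb F}_q$. They are linearly independent by Lemma \ref{L:finite}. Hence there are $\xi_1,\dots,\xi_m$ with $V(\alpha_{\xi_1},\dots,\alpha_{\xi_m})\ne0$. Proposition \ref{P:det}, with $\fb=\OO_K$, gives
\[
q^dM(L)\ge2^{-n}\Delta^{1/2}D_F^{\frac13-\frac1{6(k+1)}}\ge2^{-n}D_K^{\frac16-\frac\eps{12}},
\]
and the bound on $q$ completes the proof.
\end{proof}

\end{document}
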